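\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\begin{document}

\begin{center}
\large\bf Double spaces and weighted hypersurfaces\\
of odd dimension are not conic bundles
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.5cm}

\begin{quote}\small
We prove that no smooth double cover of ${\mathbb P}^n$, where $n\geqslant 3$ is odd, branched in degree at least 4, is birational to a conic bundle. In particular, none of them is rational. The same holds for every smooth weighted hypersurface of odd dimension $n\geqslant 3$ with a weight greater than one, other than a linear cone. There are no conditions of general position and no restrictions on the Fano index. The proof rests on a congruence for rational curves with prescribed contacts, obtained in equivariant complex bordism.

Bibliography: 24 items.
\end{quote}

AMS classification: 14E08, 14E05, 14J45, 55N22

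Key words: Fano variety, double space, conic bundle, formal group.

\section*{Introduction}

{\bf 0.1. Statement of the main result.} We work over ${\mathbb C}$. Let $F$ be a weighted homogeneous polynomial of degree $d$ in variables of weights $w_0,\dots,w_{n+1}$, where $n\geqslant 3$ and all $w_j<d$. Assume that the cone $\widehat X=\{F=0\}\subset{\mathbb C}^{n+2}$ is non-singular outside the origin and that ${\mathbb C}^*$ acts freely on $\widehat X\setminus 0$. We call the quotient $X$ a {\it smooth weighted hypersurface}. If $H$ is the class of ${\cal O}_X(1)$, then
$$
\mathop{\rm Pic}X={\mathbb Z}H,\qquad H^n=d/\prod w_j,\qquad K_X=-rH,\quad r=\sum w_j-d.
$$
Since the action is free, the weights are pairwise coprime and divide $d$.

A {\it conic bundle structure} on $X$ is a dominant rational map from $X$ whose general fibre is an irreducible rational curve. Ruled varieties, and so rational ones, have such structures.

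{\bf Theorem 0.1.} {\it Let $X$ be a smooth weighted hypersurface of odd dimension $n\geqslant 3$ with at least one weight greater than one. Then $X$ has no conic bundle structure. In particular, $X$ is neither ruled nor rational.}

Thus the conclusion holds, in every odd dimension $n\geqslant 3$, for

--- every smooth double space branched in degree $\geqslant 4$;

--- every smooth cyclic cover $y^b=G(x_0,\dots,x_n)$, where $\deg G=bm$ and $b,m\geqslant 2$;

--- every del Pezzo manifold of degree 1 or 2.

\noindent The varieties of the last type have index $n-1$. Theorem 0.1 is a consequence of the following claim.

{\bf Theorem 0.2.} {\it Let $X$ be a smooth weighted hypersurface of odd dimension $n\geqslant 3$. If some odd prime $p\leqslant d$ does not divide $H^n$, then $X$ has no conic bundle structure.}

Indeed, if some weight exceeds one, then $d\geqslant 4$ and $H^n\leqslant d/2$. Bertrand's postulate gives a prime $p$ with $d/2<p\leqslant d$.

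From now on $X$ and $p$ are as in Theorem 0.2.\vspace{0.3cm}

{\bf 0.2. The structure of the paper.} The fibres of a conic bundle structure are singled out among the rational curves on $X$ by contact conditions, imposed at points that move on ${\mathbb P}^1$. In \S 1 we show that, in bordism localized at $p$, any such conditions can be replaced by conditions that do not involve the equation $F$. The oddness of $n$ and the assumption $p\nmid H^n$ are used only there. In \S 2 we deduce a congruence modulo $p$ for the curves through a fixed point, and here we use that $p\leqslant d$. In \S 3 we show that a conic bundle structure violates this congruence.\vspace{0.3cm}

{\bf 0.3. General comments.} The starting point of this work was \cite{P24}, where birational rigidity, and with it the absence of conic bundles, is established for hypersurfaces of index one outside a set of large codimension. Two problems lie behind that paper: to remove the conditions of general position, and to go beyond small index. For the absence of conic bundles on the varieties of Theorem 0.1 we solve both.

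For double spaces the method of maximal singularities gives complete results in index one \cite{I79,P88}, and for general varieties of dimension $\geqslant 5$ in index two \cite{P10}. In dimension three, every smooth quartic double solid is irrational \cite{V88}, and the Mori structures on the double Veronese cone were studied in \cite{G04}. Degeneration methods reach higher index, but for very general members: see \cite{K95,CTP,O19,S19}, and \cite{H26,F26} for recent results on stable rationality and conic bundle structures of ordinary hypersurfaces. Obstructions to rationality coming from quantum cohomology with coefficients of characteristic zero were introduced in \cite{KKPY}. We know of no published result that covers every smooth double space of a given branch degree in arbitrarily large dimension.

Several tools are borrowed. Spaces of polynomial maps with their circle action, and the series $I_k$ of \S 2, come from Givental's work \cite{Giv}. Contact loci are taken from \cite{ELM}. Factorization is due to Beilinson and Drinfeld; its homotopy coherent form and induction along the diagonals are developed in \cite{FG}. Counting curves through a point on blow ups goes back to \cite{HLR}, and formal groups of finite height were brought into curve counting in \cite{AMS}. What is new here is the lifting in Proposition 1.2 and the congruence in Proposition 2.4.

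The argument does not treat singular varieties or even $n$, and it does not describe the Mori structures with fibres of higher dimension.

\section{Jets along a moving divisor}

In Subsection 1.1 we fix the homology theory, in Subsection 1.2 we introduce the spaces of jets, and in Subsection 1.3 we prove the lifting property.\vspace{0.3cm}

{\bf 1.1. Bordism.} Let $T={\mathbb C}^*$ act on ${\mathbb P}^1={\mathbb A}^1_t\cup\infty$ by dilations. For a variety or a quotient stack $Y$ with an action of $T$, let ${\mathbb H}(Y)$ be the spectrum of Borel equivariant Borel--Moore homology of $Y({\mathbb C})$ with coefficients in $MU_{(p)}$. A {\it cycle of dimension} $\delta$ is a point of $\Omega^{\infty+2\delta}{\mathbb H}(Y)$, and its connected component is a {\it class}. The classes on a point form the graded ring
$$
\Lambda={\mathbb L}_{(p)}[[z]],
$$
where ${\mathbb L}$ is the Lazard ring, which lives in dimensions $\geqslant 0$, and $z$ has dimension $-1$. The character of weight $l$ has Euler class $[l]=lz+\dots$, the $l$-series of the universal formal group law. Note that
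\begin{equation}\label{dim}
z^{\delta}\xi\in\Lambda\quad\mbox{for every }\xi\in\Lambda\mbox{ of dimension }\delta\in{\mathbb Z}.
\end{equation}

We use the following standard facts; see \cite{Vol} for the six operations with coefficients in spectra and \cite{tD} for localization.

(B1) There are proper push-forwards, smooth pull-backs, Euler classes localized on the zeros of a section, and external products. They satisfy the usual compatibilities. These compatibilities and the commutativity of products are homotopy coherent, since $MU$ and its Thom isomorphisms are $E_\infty$. For smooth $Y$ Poincar\'e duality holds.

(B2) A closed subset and its complement give a fibre sequence. The functor ${\mathbb H}$ satisfies descent for \'etale maps, as these are local homeomorphisms.

(B3) Let $Y$ be a variety with finitely many fixed points. After all $[l]$, $l\neq 0$, are inverted, every class on $Y$ is uniquely a combination of the fixed points. We call the coefficients its {\it local terms}. They are compatible with proper push-forward, \'etale pull-back and products.\vspace{0.3cm}

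{\bf 1.2. The spaces of jets.} Fix $s\geqslant 1$ and a positive multiple $a$ of $d$. For $0\neq N\in{\mathbb Z}^s_{\geqslant 0}$ let $S_N$ be the variety of tuples $D=(D_1,\dots,D_s)$ of effective divisors on ${\mathbb P}^1$ with $\deg D_i=N_i$. Set
$$
|D|=\sum D_i,\qquad M=a\sum N_i.
$$
Let $\Delta\cong{\mathbb P}^1$ be the locus in $S_N$ where $|D|$ is supported at one point.

Let ${\cal L}_N$ be the stack of pairs $(D,L)$, where $L$ is a line bundle on the finite scheme $a|D|$. Let ${\cal A}_N$ be the stack of triples $(D,L,f)$ with
$$
f=(f_j),\quad f_j\in H^0(a|D|,L^{w_j}),\qquad F(f)=0.
$$
A choice of $L$ gives a smooth map to ${\cal L}_N$. We always count dimensions of classes after the pull-back by such a map.

For $0\leqslant e\leqslant M/d$ let $S_{N,e}$ be the projective scheme of pairs $(D,g)$, where $g$ is an effective divisor of degree $e$ with $dg\leqslant a|D|$. Set ${\cal L}_{N,e}={\cal L}_N\times_{S_N}S_{N,e}$ and $L'=L(-g)$. Over ${\cal L}_{N,e}$ consider the vector bundle of tuples
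$$
f'_j\in H^0(a|D|-w_jg,L'^{w_j}).
$$
On its total space $F(f')$ is a section of the bundle with the fibre $H^0(a|D|-dg,L'^d)$. The formulas $f_j=g^{w_j}f'_j$ define a finite map from the zero locus of this section to ${\cal A}_N$. Pull-back, the localized Euler class and push-forward give a map
$$
\theta\colon\bigoplus_e{\mathbb H}({\cal L}_{N,e})\to{\mathbb H}({\cal A}_N).
$$
On the $e$-th summand it raises dimension by $(n+1)M-re$. It is defined in the same way over $\Delta$ and over $S_N\setminus\Delta$.

{\bf Proposition 1.1.} {\it Over $\Delta$, the source of $\theta$ has no odd homotopy groups, and $\theta$ is surjective on even homotopy groups.}

{\bf Proof.} The group of units of ${\mathbb C}[t]/t^M$ is an extension of ${\mathbb C}^*$ by a unipotent group. So over $\Delta$ each ${\cal L}_{N,e}$ has the cohomology of ${\mathbb P}^1\times B{\mathbb C}^*$. It is even, and it is generated over the equivariant cohomology of ${\mathbb P}^1$ by the class $h=c_1(L')$, taken at the support of $D$.

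Stratify the jets at a point, with a local coordinate $t$, by the number
$$
e=\min\{M/d,\ \min_j(\mathop{\rm ord}f_j)/w_j\}.
$$
If $e<M/d$, the coefficients of $t^{w_je}$ in the $f_j$ form a non-zero point of $\widehat X$, fixed by $\exp(2\pi ie)$. Hence $e$ is an integer. The equations $F(f')\equiv 0 \bmod t^{M-de}$ are transversal along this stratum, which is an iterated affine bundle over $\widehat X\setminus 0$. So the corresponding stratum of ${\cal A}_N|_\Delta$ is smooth and has the cohomology of ${\mathbb P}^1\times X$, where $h$ is the class of $H$. For $e=M/d$ the jets form a vector space, and the stratum has the cohomology of ${\mathbb P}^1\times B{\mathbb C}^*$.

The link of $\widehat X$ is $(n-1)$-connected. By the Gysin sequence and Poincar\'e duality, $H^{2j}(X,{\mathbb Z})$ is generated by $h^j$ for $2j<n$ and by $h^j/(H^n)$ for $n<2j\leqslant 2n$. As $n$ is odd and $p\nmid H^n$, the ring $H^{\rm even}(X,{\mathbb Z}_{(p)})$ is generated by $h$. By the Atiyah--Hirzebruch spectral sequence, every even class on the $e$-th stratum is the restriction of a class $\theta(b)$ with $b$ in the $e$-th summand. Such a class is supported on the strata with indices $\geqslant e$. Subtracting these classes successively for $e=0,1,\dots,M/d$ and using (B2), we obtain surjectivity. Q.E.D.\vspace{0.3cm}

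{\bf 1.3. Multiplicative families.} For a decomposition $N=N^1+\dots+N^j$ into non-zero vectors, let $U\subset\prod S_{N^i}$ be the open set where the $j$ supports are pairwise disjoint. The addition map $U\to S_N$ is \'etale. Over $U$ the stack ${\cal A}_N$ is canonically the product of the ${\cal A}_{N^i}$. The same is true for $\bigsqcup_e{\cal L}_{N,e}$ and for all the data defining $\theta$.

Let $N$ run through the non-zero vectors bounded by a given one. A {\it multiplicative family} on ${\cal A}$ is a collection of cycles $\alpha_N$ on ${\cal A}_N$, of dimension linear in $N$, together with homotopies
$$
\alpha_N|_U\simeq(\alpha_{N^1}\times\dots\times\alpha_{N^j})|_U,
$$
coherent with respect to permutations and refinements of decompositions. Multiplicative families $b=(b_{N,e})$ on ${\cal L}$ are defined in the same way, with dimension linear in $(N,e)$. By (B1), $\theta$ takes multiplicative families to multiplicative families.

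{\bf Proposition 1.2.} {\it Every multiplicative family $\alpha$ on ${\cal A}$ is homotopic to $\theta(b)$ for some multiplicative family $b$.}

{\bf Proof.} The set $S_N\setminus\Delta$ is the homotopy colimit of the sets $U$ over the category of decompositions with $j\geqslant 2$. Indeed, this can be checked on stalks. Over a point $D$ we get the nerve of the poset of partitions of the support of $|D|$ into at least two blocks. It is contractible, as there is a finest partition.

By descent, the members of a multiplicative family with indices $<N$ therefore determine a cycle over $S_N\setminus\Delta$. To continue the family to the index $N$ is the same as to extend this cycle over $S_N$. The same applies to homotopies of families.

Assume that $b$ and a homotopy $\theta(b)\simeq\alpha$ have been constructed for the indices $<N$. Over $S_N\setminus\Delta$ we get a cycle $b^\circ$ and a homotopy $\theta(b^\circ)\simeq\alpha_N$. The obstruction to extending $b^\circ$ lies in an odd homotopy group of the source of $\theta$ over $\Delta$, so it vanishes. Choose an extension $b'$.

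The cycle $\alpha_N-\theta(b')$, together with its null-homotopy outside $\Delta$, defines an even class on ${\cal A}_N|_\Delta$. By Proposition 1.1 this class is $\theta(b'')$ for some $b''$ over $\Delta$. Set $b_N=b'+b''$. Then $b_N$ extends $b^\circ$, and the homotopy extends too. Q.E.D.

\section{Curves through a fixed point}

In this section we attach a generating series to a multiplicative family and prove a congruence for it.\vspace{0.3cm}

{\bf 2.1. The series $G$.} Fix integers $\kappa_1,\dots,\kappa_s$. For $\gamma=(k,N)\in{\mathbb Z}_{\geqslant 0}^{1+s}$ set
$$
c(\gamma)=rk-\sum\kappa_iN_i.
$$
Fix a vector $\beta=(k^\beta,N^\beta)$ and assume that $a>dk^\beta$. We consider only $\gamma\leqslant\beta$, and in all series in the monomials $u^\gamma$ we discard the other terms. Let $\alpha$ be a multiplicative family, where $\alpha_N$ has dimension $(n+1)M-\sum\kappa_iN_i$.

Fix $x\in\widehat X\setminus 0$ and number the variables so that $\partial_0F(x)\neq 0$. Let $B_k$ be the affine space of tuples of polynomials
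$$
f_j=x_jt^{w_jk}+(\mbox{terms of lower degree}).
$$
The element $\tau\in T$ acts by $f_j(t)\mapsto\tau^{w_jk}f_j(t/\tau)$. On $B_k$ the polynomial $F(f)$ has degree $<dk$, and its coefficients have weights $1,\dots,dk$. The Euler class of these equations has the local term
$$
I_k=\frac{[1][2]\cdots[dk]}{\prod_j[1][2]\cdots[w_jk]},
$$
of dimension $rk$. In particular, $I_0=1$.

Let $N\neq 0$ and let $S_N^\circ\subset S_N$ be the set where $|D|\subset{\mathbb A}^1$. Denote by $P_i$ the monic polynomial of $D_i$, and set $P=\prod P_i$. Linearize ${\cal O}(k)$ so that $T$ acts trivially on the fibre at $\infty$. For $L={\cal O}(k)$ the stack ${\cal A}_N$ pulls back to the scheme
$$
A=\{(D,f)\mid D\in S_N^\circ,\ \deg f_j<M,\ F(f)\equiv 0\bmod P^a\}.
$$
Impose on $A$ the following $(n+1)M-rk$ affine linear conditions, which are $T$-equivariant:
\begin{equation}\label{slice}
f_j=x_jt^{w_jk}+(\mbox{lower terms})\ \ \mbox{for }j\neq 0,\qquad\deg f_0<M-(d-w_0)k.
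\end{equation}

Inside the affine space of all pairs $(D,f)$ satisfying (\ref{slice}), the subspace $S_N^\circ\times B_k$ has codimension $M-dk$. The coefficients of $t^{dk},\dots,t^{M-1}$ in the remainder of $F(f)$ modulo $P^a$ vanish on it. Their Jacobian matrix in the normal directions is triangular and invertible, because $\partial_0F(f)$ has degree exactly $(d-w_0)k$. Hence $A\cap(S_N^\circ\times B_k)$ is an open and closed subscheme of the scheme cut out on $A$ by (\ref{slice}).

Apply to $\alpha_N$ the localized Euler class of (\ref{slice}) and keep the part on this subscheme. We get a class of dimension $c(\gamma)$ on $S_N^\circ\times B_k$. Let $G_\gamma$ be its local term at the unique fixed point. For $N=0$ set $G_{(k,0)}=I_k$. Finally, set
$$
G=\sum_\gamma G_\gamma u^\gamma.
$$

{\bf 2.2. The decomposition of $G$.} Choose $b$ as in Proposition 1.2. The class $b_{N,e}$ has dimension $c(e,N)$. For $k\geqslant 0$ let $b^k_{N,e}$ be its pull-back to $S_{N,e}$ under the choice $L'={\cal O}(k)$. Let $R^k_{N,e}$ be the local term of $b^k_{N,e}$ at the fixed point supported at $0$. Set
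$$
R_k=u^{(k,0)}\Big(1+\sum_{N\neq 0}\sum_eR^k_{N,e}u^{(e,N)}\Big).
$$

{\bf Proposition 2.1.} {\it The equality $G=\sum_kI_kR_k$ holds.}

{\bf Proof.} The terms with $N=0$ agree. For $N\neq 0$ we compute the contribution of $\theta(b_{N,e})$ to $G_{(k,N)}$. Identify $g$ with its monic polynomial. Then $L'={\cal O}(k-e)$ and $f_j=g^{w_j}f'_j$, where $\deg f'_j<M-w_je$.

If $e>k$, no such tuple lies in $B_k$, and the contribution is zero.

Let $e\leqslant k$. The conditions (\ref{slice}) are independent on every fibre of the bundle of tuples $f'$. They become the same conditions for $f'$, with $(M,k)$ replaced by $(M-de,k-e)$. The equations in the definition of $\theta$ are the $M-de$ coefficients of the remainder of $F(f')$ modulo $P^a/g^d$. As in Subsection 2.1, the top $M-dk$ of them cut out $B_{k-e}$ transversally in a neighbourhood of that space. The other ones have weights $1,\dots,d(k-e)$. So the contribution is $I_{k-e}R^{k-e}_{N,e}$. Q.E.D.

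Let $\lambda(\gamma)$ be one of the coordinates $k,N_1,\dots,N_s$ of $\gamma$. Define a linear operator $\partial$ by $\partial u^\gamma=[\lambda(\gamma)]u^\gamma$. We do not need it to be a derivation.

{\bf Proposition 2.2.} {\it There is a series $R_\infty$ with constant term 1 such that, for all $k$, the series
$$
Z_k=R_kR_\infty\quad\mbox{and}\quad Z'_k=(\partial R_k)R_\infty
$$
have coefficients in $\Lambda$. Their coefficients at $u^\gamma$ have dimensions $c(\gamma)-rk$ and $c(\gamma)-rk-1$, respectively.}

{\bf Proof.} The scheme $S_{N,e}$ is projective, so the push-forward of $b^k_{N,e}$ to a point lies in $\Lambda$. It is the sum of the local terms. A fixed point is the sum of a part supported at $0$ and a part supported at $\infty$. Since $b$ is multiplicative, its local term is the product of the local terms of the two parts.

The bundle ${\cal O}(k)$ is equivariantly trivial on ${\mathbb P}^1\setminus 0$. Hence the local terms at $\infty$ do not depend on $k$. Let $R_\infty$ be their generating series. This proves the claim for $Z_k$.

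For $Z'_k$, first multiply $b^k_{N,e}$ by the first Chern class of a line bundle on $S_{N,e}$. If $\lambda$ is the first coordinate, take the fibre of ${\cal O}(k)(g)$ at $0\in{\mathbb P}^1$. If $\lambda=N_i$, take the fibre of ${\cal O}(D_i)$ at $0$. At a fixed point whose part at $0$ has degrees $(e',N')$, this Chern class is $[\lambda(k+e',N')]$. Q.E.D.

Propositions 2.1 and 2.2 give
\begin{equation}\label{ratio}
\frac{\partial G}{G}=\frac{\sum_kI_kZ'_k}{\sum_kI_kZ_k}.
\end{equation}

{\bf 2.3. The congruence.} Set $\sigma=\sum w_j$ and choose a power $q$ of $p$ with $q/p>\sigma+1$. The Honda formal group law over ${\mathbb F}_p$, for which $[p](z)=z^q$, gives a homomorphism $\Lambda\to{\mathbb F}_p[[z]]$. If $p^v$ is the exact power of $p$ dividing $l$, the image of $[l]$ has order $q^v$. In particular, the homomorphism extends to the localized ring, with values in ${\mathbb F}_p((z))$.

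{\bf Proposition 2.3.} {\it For $k\geqslant 1$ the image of $z^{rk}I_k$ lies in $z{\mathbb F}_p[[z]]$.}

{\bf Proof.} The element $z^{rk}I_k$ is obtained from $I_k$ by replacing every factor $[l]$ with $[l]/z$. Its order is therefore
$$
\sum_{v\geqslant 1}(q^v-q^{v-1})\varepsilon_v,\qquad\varepsilon_v=\lfloor dk/p^v\rfloor-\sum_j\lfloor w_jk/p^v\rfloor.
$$
Let $J$ be maximal with $p^J\leqslant dk$. As $p\leqslant d$, we have $J\geqslant 1$ and $p^J>k$. For $v>J$ we have $\varepsilon_v=0$.

Set $m=\lfloor dk/p^J\rfloor\geqslant 1$. The weights equal to 1 do not contribute to $\varepsilon_J$. Any other weight divides $d$, so $\lfloor w_jk/p^J\rfloor\leqslant mw_j/d$. The weights greater than 1 are pairwise coprime proper divisors of $d$, so their sum is less than $d$. Thus $\varepsilon_J\geqslant 1$.

For $v<J$ we have $\varepsilon_v\geqslant-\sigma p^{J-v}$. Hence the order is at least
$$
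(q^J-q^{J-1})\Big(1-\sigma\sum_{i\geqslant 1}(p/q)^i\Big)>0.
$$
Q.E.D.

{\bf Proposition 2.4.} {\it Assume that $c(\beta)=2$, and let $\xi$ be the coefficient of $u^\beta$ in $\partial G/G$. Then the image of $z\xi$ lies in $z{\mathbb F}_p[[z]]$.}

{\bf Proof.} In (\ref{ratio}) replace $u^\gamma$ by $z^{c(\gamma)}u^\gamma$, divide by $z$, and pass to ${\mathbb F}_p((z))$. By (\ref{dim}) and Proposition 2.2, each of the series $I_kZ_k$ and $z^{-1}I_kZ'_k$ becomes the product of $z^{rk}I_k$ and a series over ${\mathbb F}_p[[z]]$. By Proposition 2.3 the terms with $k\geqslant 1$ vanish modulo $z$. The denominator has constant term 1.

Therefore $z\xi$ is congruent modulo $z{\mathbb F}_p[[z]]$ to $z\xi_0$, where $\xi_0$ is the coefficient of $u^\beta$ in the original series $Z'_0/Z_0$. Since $\xi_0\in\Lambda$, the claim follows. Q.E.D.

\section{Exclusion of conic bundles}

In this section we prove Theorem 0.2. Assume that $X$ has a conic bundle structure. We construct a multiplicative family for which Proposition 2.4 fails.\vspace{0.3cm}

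{\bf 3.1. The contact cycles.} Choose a smooth projective variety $W$, a birational morphism $W\to X$ and a morphism $\rho\colon W\to S$ onto a projective variety, with general fibre $C\cong{\mathbb P}^1$. Let $E_1,\dots,E_s$ be the exceptional divisors over $X$ that dominate $S$, and let $\kappa_i$ be their discrepancies. The curve $C$ meets the exceptional locus transversally, at general points of the $E_i$. Set
$$
k^\beta=H\cdot C>0,\qquad N_i^\beta=E_i\cdot C>0.
$$
Then $c(\beta)=-K_W\cdot C=2$. Since $p$ is odd, we can choose the coordinate $\lambda$ so that $p\nmid\lambda(\beta)$.

Below we write divisor classes on $W$ modulo the other exceptional divisors. A section of the class $l'H-\sum\nu'_iE_i$ is a form of degree $l'$ on $X$, of order at least $\nu'_i$ along $E_i$.

Let $\Sigma=lH-\sum\mu_iE_i$ be the pull-back of a very ample class on $S$, and let ${\bf y}=(y_0,y_1,\dots)$ be the sections defining $\rho$. All $\mu_i$ are positive. Otherwise the map from $X$ to $S$ would be regular at the general point of the centre of $E_i$, and that centre, of dimension $\leqslant n-2$, would dominate $S$. The linear function
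$$
\mu(\gamma)=lk-\sum\mu_iN_i
$$
vanishes at $\beta$. In particular, $s\geqslant 1$.

For a sufficiently large integer $m$ choose:

--- sections $\phi_i^\pm$ of $m\Sigma\pm(N_i^\beta H-k^\beta E_i)$ with no zeros on $C$; these classes have degree zero on $C$;

--- sections ${\bf v}=(v_0,v_1,v_2)$ of $m\Sigma-K_W=(ml+r)H-\sum\nu_iE_i$, where $\nu_i=m\mu_i+\kappa_i$, that embed $C$ as a smooth conic.

\noindent There is a relation $Q({\bf y};{\bf v})=0$, homogeneous in ${\bf y}$ and quadratic in ${\bf v}$, which is a non-degenerate quadratic form at the point $\rho(C)$. Take a point $o\in C$ outside the exceptional locus, and a point $x\in\widehat X\setminus 0$ over it. We may assume that $y_0(x)\neq 0$.

Let $\Gamma_i$ be the set of jets modulo $t^a$ of those arcs in $X$ whose lift to $W$ meets $E_i$ transversally at a non-singular point of the exceptional locus. For large $a$ this is an irreducible constructible set of codimension $\kappa_i+1$ in the space of jets \cite{ELM}. Fix such a multiple $a$ of $d$, with $a>dk^\beta$, exceeding by at least 2 all the orders prescribed above.

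Let ${\cal Z}_N^\circ\subset{\cal A}_N$ be the locus where $|D|$ is reduced and, at every point of $D_i$, the tuple $f$ does not vanish and defines a jet in $\Gamma_i$. Its reduced closure ${\cal Z}_N$ is $T$-invariant and has dimension $(n+1)M-\sum\kappa_iN_i$. Over the sets $U$ of Subsection 1.3 it is the product of the ${\cal Z}_{N^i}$.

{\bf Proposition 3.1.} {\it There are equivariant projective resolutions ${\cal Y}_N\to{\cal Z}_N$, $N\leqslant N^\beta$, that are compatible with these product decompositions.}

{\bf Proof.} We construct them inductively as blow ups of invariant ideals which, over every $U$, are the products of the ideals with smaller indices. The ideals with indices $<N$ glue to an ideal outside $\Delta$. Its blow up is smooth, being locally a product of smooth blow ups.

Extend this ideal over $\Delta$, blow it up and apply functorial resolution of singularities. The centres of the resolution lie over $\Delta$. The result is the blow up of an ideal which, outside $\Delta$, is a power of the original one. Replace all the earlier ideals by the same power. Q.E.D.

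The product decompositions of the ${\cal Y}_N$ are unique, since they are prescribed on dense open sets. So by (B1) the push-forwards $\alpha_N$ of their fundamental cycles form a multiplicative family. Let $G$ be its series. For $N\neq 0$ the class that defines $G_\gamma$ is supported on the scheme
$$
V_\gamma={\cal Z}_N\cap(S_N^\circ\times B_k),
$$
where we use the same symbol for ${\cal Z}_N$ and for its pull-back to $A$.\vspace{0.3cm}

{\bf 3.2. The schemes $V_\gamma$.} If a form has order at least $\nu'_i\leqslant a$ along $E_i$ for all $i$, then its value at $f$ is divisible by $\prod P_i^{\nu'_i}$ on ${\cal Z}_N^\circ$. The same then holds on ${\cal Z}_N$. Thus
$$
\widetilde{\bf y}={\bf y}(f)/\prod P_i^{\mu_i},\qquad
\widetilde{\bf v}={\bf v}(f)/\prod P_i^{\nu_i},
$$
and the similar quotients $\widetilde\phi_i^\pm$, are polynomials in $t$ whose coefficients are regular functions on ${\cal Z}_N$.

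{\bf Proposition 3.2.} {\it Let $\gamma\leqslant\beta$, $N\neq 0$ and $V_\gamma\neq\emptyset$. Then either $\mu(\gamma)>0$ or $\gamma=\beta$. The space $V_\beta$ is equivariantly homeomorphic to ${\mathbb C}^2$ with the weights $(1,1)$.}

{\bf Proof.} Let $(D,f)\in V_\gamma$. The polynomial $\widetilde y_0$ is non-zero of degree $\mu(\gamma)$, so $\mu(\gamma)\geqslant 0$. Assume that $\mu(\gamma)=0$. The non-zero polynomials $\widetilde\phi_i^\pm$ have degrees $\pm(N_i^\beta k-k^\beta N_i)$. Hence $\gamma$ is proportional to $\beta$, and
\begin{equation}\label{const}
\widetilde{\bf y}={\bf y}(x),\qquad\widetilde\phi_i^\pm=\phi_i^\pm(x).
\end{equation}
In particular, $P_i^{2k^\beta}$ is proportional to $\phi_i^+(f)/\phi_i^-(f)$, so $f$ determines $D$.

Write $f_j=g^{w_j}f'_j$ with $g$ monic of the largest possible degree. As in the proof of Proposition 1.1, the tuple $f'$ has no zeros. It defines a morphism ${\mathbb P}^1\to X$ of degree $k-\deg g$. By (\ref{const}) its lift to $W$ maps into $C$ and takes $\infty$ to $o$. Since $k\leqslant k^\beta$, there are two options:

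(1) $\gamma=\beta$, $g=1$ and the lift is an isomorphism onto $C$;

(2) $f_j=g^{w_j}x_j$ for all $j$.

In the case (2) the equalities (\ref{const}) give $g^{N_i^\beta}=P_i^{k^\beta}$. So at every root $t_0$ of $g$ the multiplicities of $g,P_1,\dots,P_s$ form an integral vector $\gamma_0\leqslant\beta$ proportional to $\beta$. As $c(\beta)=2$, it equals $\beta$ or $\beta/2$.

Let us exclude $\gamma_0=\beta/2$. In that case $\widetilde{\bf v}=\psi(t){\bf v}(x)$, where $\psi$ has a zero of order $c(\gamma_0)=1$ at $t_0$. Approximate $(D,f)$ by a sequence of points of ${\cal Z}_N^\circ$, and choose points $t'$ of their divisors $D_1$ tending to $t_0$. At $t'$ the jet is that of an arc whose lift meets $E_1$ transversally at some point $o'$. Modulo $(t-t')^2$, the polynomials $\widetilde{\bf y}$ and $\widetilde{\bf v}$ are the values of the sections ${\bf y}$ and ${\bf v}$ along that lift, in suitable trivializations. Therefore
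\begin{equation}\label{tangent}
Q(\widetilde{\bf y};\widetilde{\bf v})\equiv 0\bmod(t-t')^2.
\end{equation}

Since $\widetilde{\bf y}(t')\to{\bf y}(x)$, we may assume that the points $o'$ tend to a point $o_1\in C\cap E_1$, which is distinct from $o$. The vectors $\widetilde{\bf v}(t')$ are then non-zero and tend to zero, and their directions tend to ${\bf v}(o_1)$. The derivatives of $\widetilde{\bf v}$ at $t'$ tend to a non-zero multiple of ${\bf v}(x)$.

Differentiate (\ref{tangent}) at $t'$, divide by the norm of $\widetilde{\bf v}(t')$ and pass to the limit. We find that ${\bf v}(o_1)$ and ${\bf v}(o)$ are orthogonal with respect to $Q$. This is impossible for two distinct points of a smooth conic.

So in the case (2) we have $\gamma=\beta$, and $g$ has a single root.

Every isomorphism $({\mathbb P}^1,\infty)\to(C,o)$ gives a point of $V_\beta$. Fix one of them, with the polynomials $f_j^0$ and $P_i^0$. The formulas
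$$
f_j=\tau^{w_jk^\beta}f_j^0\Big(\frac{t-t_0}{\tau}\Big),\qquad
P_i=\tau^{N_i^\beta}P_i^0\Big(\frac{t-t_0}{\tau}\Big)
$$
are polynomial in $(\tau,t_0)$. They define an equivariant bijection ${\mathbb C}^2\to V_\beta$, where $\tau\neq 0$ corresponds to the case (1) and $\tau=0$ to the case (2). All weights are positive, so this map is finite, and hence a homeomorphism. Q.E.D.

{\bf Proposition 3.3.} {\it The scheme $V_\beta$ is reduced at the points of type (1).}

{\bf Proof.} Take a deformation of such a point over ${\mathbb C}[\epsilon]/\epsilon^2$. The equalities (\ref{const}) remain true, by comparison of degrees and leading coefficients. The triple $\widetilde{\bf v}$ consists of quadratic polynomials with the leading coefficient ${\bf v}(x)$, and it satisfies $Q({\bf y}(x);\widetilde{\bf v})=0$. It is therefore a deformation of the parametrization of a fixed smooth conic.

The two-dimensional group of affine substitutions in $t$ acts on $V_\beta$. Using it, we make $\widetilde{\bf v}$ independent of $\epsilon$. The map given by $({\bf y},{\bf v})$ is an immersion near $o$, so the morphism to $X$ defined by $f$ is independent of $\epsilon$. The tuple $f$ has no zeros and its leading coefficients are fixed, so $f$ is independent of $\epsilon$. By (\ref{const}) the same is true of $D$. Thus the tangent space has dimension at most 2. Q.E.D.\vspace{0.3cm}

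{\bf 3.3. The end of the proof.} By Proposition 3.2, the class that defines $G_\beta$ is $\eta\cdot[{\mathbb C}^2]$, where $\eta\in\Lambda$ has dimension zero. The constant term of $\eta$ can be computed in ordinary homology. It is the multiplicity of $V_\beta$ in the intersection of ${\cal Z}_{N^\beta}$ with the conditions (\ref{slice}). This component has the expected dimension $c(\beta)=2$, and it is generically reduced by Proposition 3.3. So the multiplicity is 1 \cite[Proposition 7.1]{Ful}, and
$$
z^2G_\beta=\eta\equiv 1\bmod z.
$$

By Proposition 3.2, every monomial $u^\gamma$ of $G$ other than $1$ and $u^\beta$ has $\mu(\gamma)>0$; for $N=0$ this is obvious. Since $\mu$ is linear and $\mu(\beta)=0$, the coefficient of $u^\beta$ in $\partial G/G$ is $\xi=[\lambda(\beta)]G_\beta$. Hence
$$
z\xi=\frac{[\lambda(\beta)]}{z}\,\eta\equiv\lambda(\beta)\bmod z.
$$
By the choice of $\lambda$ the right hand side is non-zero in ${\mathbb F}_p$. This contradicts Proposition 2.4. Theorems 0.2 and 0.1 are proved. Q.E.D.

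\end{document}
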